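\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MW}{\mathrm{match}}
\newcommand{\opt}{\mathrm{opt}}

\begin{document}

\title[Re-entrance in the random-bond Ising model]
{Re-entrance in the random-bond Ising model: ground states and the Nishimori point}
\author{Claude}
\date{Autonomous unpublished manuscript}

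\begin{abstract}
Nishimori conjectured that the boundary of the ferromagnetic phase of the random-bond Ising model drops vertically from the multicritical point to zero temperature. Simulations indicate that it bends back instead. We prove that it is not vertical, for the $\pm J$ model on $\Z^2$ and for the Gaussian model on $\Z^d$, $d\ge2$. In an interval of disorder strengths, these models are ferromagnetic at the Nishimori temperature, but their ground states are not. We also prove that the threshold of minimum-weight matching for the toric code is strictly smaller than the optimal threshold. The proofs show that ground states ignore certain local information about the couplings, and that ignoring it is at least as costly as a fixed increase of the disorder.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

The phase transition of the Ising ferromagnet on $\Z^2$ can be located exactly. Kager, Lis and Meester \cite{KLM} do this by showing that the signed loop expansion converges whenever all edge weights are smaller than $\sqrt2-1$ in absolute value. Their expansion allows weights of both signs, but the bound does not see the signs, so it does not reach the transition of a frustrated model. In this paper we settle a long-standing question about that transition: does ferromagnetic order survive as much disorder in the ground state as it does at positive temperature?

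Let $\Lambda_n=[-n,n]^d\cap\Z^d$, let $o$ be the origin, and let $E$ be the set of nearest-neighbour edges with at least one endpoint in $\Lambda_n$. For a spin configuration $\sigma$ and an edge $e=vw$ we write $\sigma_e=\sigma_v\sigma_w$. Given couplings $(J_e)$, we denote by $\ave{\,\cdot\,}_{n,\beta}$ the expectation for the weights
\[
\exp\Bigl(\beta\sum_{e\in E}J_e\sigma_e\Bigr),\qquad \sigma_v=+1\text{ for }v\notin\Lambda_n .
\]
For $\beta=\infty$ this means the uniform measure on the \emph{ground states}, the configurations that maximize the sum. The couplings are independent, with one of the following two laws.
\begin{itemize}
\item In the \emph{$\pm J$ model}, $J_e=-1$ with probability $p\in(0,\frac12)$ and $J_e=+1$ otherwise. We put $b(p)=\frac12\ln\frac{1-p}{p}$.
\item In the \emph{Gaussian model}, $J_e$ is normal with mean $\mu>0$ and variance~$1$. We put $b(\mu)=\mu$.
\end{itemize}
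The curve $\beta=b$ is the \emph{Nishimori line}. The averaged magnetization is
\[
M_n(p,\beta)=\E\ave{\sigma_o}_{n,\beta},
\]
and $M_n(\mu,\beta)$ is defined in the same way.

The Nishimori line is the most favourable place for order \cite{Nis81}: for all $\beta\in(0,\infty]$,
\begin{equation}
\label{eq:nishimori}
M_n(p,\beta)^2\le M_n\bigl(p,b(p)\bigr).
\end{equation}
The right-hand side is nonincreasing in $n$ and in $p$. The same holds in the Gaussian model, where it is nondecreasing in $\mu$. The \emph{Nishimori point} of each model is
\[
\begin{aligned}
p_N&=\sup\bigl\{p:\lim_n M_n(p,b(p))>0\bigr\},\\
\mu_N&=\inf\bigl\{\mu:\lim_n M_n(\mu,b(\mu))>0\bigr\}.
\end{aligned}
\]
For $d\ge2$ one has $0<p_N<\frac12$ and $0<\mu_N<\infty$; see Section~\ref{ssec:thresholds}. By \eqref{eq:nishimori}, there is no ferromagnetic order at any temperature when $p>p_N$. Nishimori \cite{Nis86} and Kitatani \cite{Kit} argued that the phase boundary below the Nishimori point is vertical, so that for $p<p_N$ order would persist down to zero temperature. Our results show that this is false.

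\begin{corollary}[Re-entrance]
\label{cor:reentrance}
For the $\pm J$ model on $\Z^2$ there is an $\eps>0$ such that for all $p\in(p_N-\eps,p_N)$,
\[
\lim_{n\to\infty}M_n\bigl(p,b(p)\bigr)>0
\qquad\text{and}\qquad
\lim_{n\to\infty}M_n(p,\infty)=0 .
\]
For the Gaussian model on $\Z^d$, $d\ge2$, the same holds for all $\mu\in(\mu_N,\mu_N+\eps)$, with $\eps=\eps(d)>0$.
\end{corollary}

The numerical evidence for re-entrance is strong. For the $\pm J$ model on $\Z^2$ one finds $p_N\approx0.109$, whereas the ground states lose their order near $p=0.103$ \cite{WHP,PHP,PPV}. The closest rigorous result that we know of is due to Pei \cite{Pei}, who proves re-entrance on a decorated square lattice, and also proves that the boundary is vertical in the mean-field model. We are not aware of an earlier proof for $\Z^d$ itself in any dimension.

Our results compare the Nishimori line with zero temperature. We do not prove that the phase boundary has already moved at each temperature strictly between the two, and the gap $\eps$ that we obtain is not explicit.

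The main results are stated in Sections \ref{ssec:main} and~\ref{ssec:toric}. Section~\ref{ssec:local} contains the two deterministic theorems on which the $\pm J$ case rests, and a discussion of where the ideas come from. These two theorems are proved in Section~\ref{sec:local}, and the results about the random-bond models in Section~\ref{sec:proofs}.

\subsection{Main results for the Ising model}
\label{ssec:main}

We improve \eqref{eq:nishimori} at zero temperature by a shift of the disorder parameter that does not depend on the volume.

\begin{theorem}
\label{thm:pm}
Consider the $\pm J$ model on $\Z^2$. For every compact interval $I\subset(0,\frac12)$ there is an $\eps>0$ such that for all $p\in I$ and $n\ge60$,
\[
M_n(p,\infty)^2\le M_{n-1}\bigl(p+\eps,b(p+\eps)\bigr).
\]
\end{theorem}

\begin{theorem}
\label{thm:gauss}
Consider the Gaussian model on $\Z^d$, $d\ge2$. For every compact interval $I\subset(0,\infty)$ there is an $\eps>0$ such that for all $\mu\in I$ and $n\ge1$,
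\[
M_n(\mu,\infty)^2\le M_{n-1}\bigl(\mu-\eps,b(\mu-\eps)\bigr).
\]
\end{theorem}

\subsection{The toric code}
\label{ssec:toric}

Dennis, Kitaev, Landahl and Preskill \cite{DKLP} related the $\pm J$ model to error correction in the toric code. Take $\pm J$ couplings on the $L\times L$ square torus, and regard the negative edges as errors. A \emph{decoder} is told the product of $J$ around every plaquette, and returns signs $\hat J$ with the same plaquette products. It \emph{fails} unless the product of $J\hat J$ along every cycle of the torus is $+1$.

The \emph{matching decoder} chooses $\hat J$ uniformly among the candidates with the fewest negative edges, which is a ground state problem. Let $F^{\MW}_L(p)$ be its failure probability, and let $F^{\opt}_L(p)$ be the smallest failure probability of any decoder. The thresholds $p_{\MW}$ and $p_{\opt}$ are the suprema of the $p<\frac12$ for which these probabilities tend to $0$ as $L\to\infty$. A vertical phase boundary would suggest that the two thresholds coincide.

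\begin{theorem}
\label{thm:toric}
For every compact interval $I\subset(0,\frac12)$ there is an $\eps>0$ such that for all $p\in I$ and $L\ge180$,
\[
F^{\opt}_L(p+\eps)\le4F^{\MW}_L(p).
\]
\end{theorem}

\begin{corollary}[Matching is not optimal]
\label{cor:toric}
We have $p_{\MW}<p_{\opt}$.
\end{corollary}

\subsection{Screening and transmission}
\label{ssec:local}

Let $B=[-7,7]^2\cap\Z^2$. We call an edge \emph{inner} if it has an endpoint in the interior $B\setminus\partial B$, and we call the edge $e_0$ from $(0,0)$ to $(1,0)$ the \emph{centre}. A \emph{pattern} is a choice of signs on all inner edges other than $e_0$. An edge with sign $y_e$ is \emph{unsatisfied} if $y_e\sigma_e=-1$.

Our first local theorem says that a suitable pattern hides the sign of the centre from the ground states.

\begin{theorem}[Screening]
\label{thm:screening}
There is a pattern with the following property. For either sign on $e_0$ and any spins on $\partial B$, every choice of the interior spins that minimizes the number of unsatisfied inner edges has $\sigma_{e_0}=+1$.
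\end{theorem}

The second says that at positive temperature no pattern can do this, in a strong sense. Let $R$ be a rectangle in $\Z^2$ containing $[-30,30]^2$, and fix a pattern and a number $t\in(0,1)$. Call the edges of $R$ that are not inner \emph{free}. Let $\nu>0$ and $\rho$ be real functions of the spins on $\partial R$ that are \emph{even}, that is, invariant under $\sigma\mapsto-\sigma$. In the applications, $\nu$ is the weight coming from outside $R$, and $\rho$ is the conditional expectation of an observable. Given signs $y$ on the free edges and a sign $\xi$, extend $y$ by the pattern and by $y_{e_0}=\xi$, and put
\begin{equation}
\label{eq:m}
m(y,\xi)=
\frac{\sum_\sigma\rho(\sigma)\nu(\sigma)\prod_e(1+ty_e\sigma_e)}
{\sum_\sigma\nu(\sigma)\prod_e(1+ty_e\sigma_e)}.
\end{equation}
The sums are over all spin configurations on $R$, and the products over all edges of $R$.

\begin{theorem}[Transmission]
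\label{thm:transmission}
If $\rho$ is not constant, then there is a choice of $y$ for which $m(y,+)\ne m(y,-)$.
\end{theorem}

To use these theorems, we view the Nishimori line as a problem of Bayesian inference \cite{Iba}, in which the couplings are noisy observations of a hidden spin configuration. By Theorem~\ref{thm:screening}, the ground states can be computed without some of the observations. By Theorem~\ref{thm:transmission}, those observations are worth a fixed fraction of all the others.

Several of the ingredients have a history. Comparing two derivatives by a local modification is the method of Aizenman and Grimmett \cite{AG}. We apply it to a conditional variance, which supplies the monotonicity that the frustrated model lacks. Comparing a noisy observation with an erasure, as in Lemma~\ref{lem:erasure}, is standard in information theory; see \cite{PW}. The screening that we use for Gaussian couplings is a variant of the super-satisfied edges of Newman and Stein \cite{NS}, and Lemma~\ref{lem:tying} follows Catlin's reduction method \cite{Catlin}.

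The main difficulty is Theorem~\ref{thm:transmission}. In percolation, one reroutes a pivotal edge by opening and closing edges. In the $\pm J$ model no edge can be removed or made rigid, and different contributions can cancel. We get around this by applying the subgraph expansion of \cite[Section~3.1]{KLM} to two copies of the system, in the variables of Ginibre \cite{Gin}. The edges of a subgraph then tie the two copies together exactly.

\section{Proofs of the local theorems}
\label{sec:local}

We prove Theorem~\ref{thm:screening} in Section~\ref{ssec:screening}. The proof of Theorem~\ref{thm:transmission} is prepared in Sections \ref{ssec:tying} and~\ref{ssec:corners}, and completed in Section~\ref{ssec:expansion}.

\subsection{A pattern that screens its centre}
\label{ssec:screening}

\begin{proof}[Proof of Theorem~\ref{thm:screening}]
Write $\|v\|$ for the $L_1$ norm, and let $D=\{v:\|v\|\le6\}$. There are $24$ vertices $w$ of norm $7$ off the coordinate axes. Each is joined to $D$ by one horizontal and one vertical edge. We give these $24$ vertical edges the sign $-1$, and all other edges of the pattern the sign $+1$.

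For each such $w$, the plaquette that contains $w$ and its two neighbours in $D$ has exactly one negative edge. It therefore contains an unsatisfied edge in every configuration. Only four edges, those from norm $5$ to norm $6$ on the axes, belong to two of these plaquettes. So the $24$ plaquettes always contain at least $20$ unsatisfied edges, and all of these touch $D$.

Suppose now that we make the spins on $D$ constant and keep the other spins. Exactly one of the two edges from each $w$ to $D$ is then unsatisfied. Four more edges leave $D$, along the axes, and we can choose the constant so that at most two of them are unsatisfied. Inside $D$, only $e_0$ can be unsatisfied. Hence a minimizer has at most $27$ unsatisfied edges touching $D$.

Let $\sigma$ be a minimizer with $\sigma_{e_0}=-1$, extended by $+1$ outside $B$. The edges with $\sigma_e=-1$ are dual to a finite even subgraph. So there is a simple dual cycle $\gamma$ that crosses $e_0$ and crosses only edges with $\sigma_e=-1$. Define the \emph{level} of an edge as the larger norm of its endpoints. Then $e_0$ has level $1$, and the levels of two edges of the same plaquette differ by at most~$1$.

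If $\gamma$ crosses only edges of level at most $5$, flip the spins inside $\gamma$. At least three edges become satisfied and at most one becomes unsatisfied, which is impossible. So $\gamma$ crosses an edge of level at least $6$. Each of the two arcs of $\gamma$ between $e_0$ and that edge crosses edges of levels $2,3,4$ and $5$. These eight edges are unsatisfied and lie in none of the $24$ plaquettes. This gives $28$ unsatisfied edges touching $D$, a contradiction.
\end{proof}

\subsection{Connected subgraphs with prescribed odd vertices}
\label{ssec:tying}

For a set of edges $F$, let $\delta F$ be the set of vertices of odd degree in $F$. We call a finite family of plaquettes \emph{linked} if any two of its members are joined by a sequence of members in which consecutive ones share an edge.

\begin{lemma}
\label{lem:tying}
Let $\cH$ be a linked family of plaquettes with vertex set $X$. Let $P_0$ be a further plaquette that shares an edge $g$ with a member of $\cH$, and whose other two vertices are not in $X$. For every $U\subset X$ of even size there is a set $F$ of edges of these plaquettes such that $\delta F=U$ and $X$ lies in one component of $F$.
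\end{lemma}

\begin{proof}
We build up $X$ from the two endpoints of $g$, and show that the conclusion holds at each stage. At the start, take $F=\{g\}$ if $U$ is nonempty, and the four edges of $P_0$ if $U$ is empty.

Now add the plaquettes of $\cH$ one by one, beginning with one that contains $g$, so that each later one shares an edge with an earlier one. A step that adds any vertices is of one of two kinds.

It may add one vertex $v$ with two old neighbours. We then take one of these two edges if $v\in U$, and both if $v\notin U$.

Or it may add two vertices $v,w$ on a path $(v',v,w,w')$ with $v'$ and $w'$ old. We then take all three edges if $v,w\notin U$. We take $v'v$ and $ww'$ if $v,w\in U$. We take $vw$ and $ww'$ if only $v$ is in $U$, and symmetrically if only $w$ is.

In each case the chosen set $F'$ joins the new vertices to old ones and gives them the right parity. So $U\mathbin{\triangle}\delta F'$ is a set of old vertices of even size. Add to $F'$ the edges that the previous stage provides for this set.
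\end{proof}

\subsection{Removing a corner}
\label{ssec:corners}

Write $t=\tanh b$, so that $1+ty_e\sigma_e$ is a constant multiple of $e^{by_e\sigma_e}$. For a vertex $v$, let $\sigma^v$ be $\sigma$ with the spin at $v$ flipped. A function \emph{depends on} $v$ if it is not invariant under this flip.

Suppose that a vertex $c$ has exactly two edges in the current graph, $cv$ and $cw$, and that both are free. Fix their signs $y_1$ and $y_2$, and carry out the sums over $\sigma_c$ in \eqref{eq:m}. The result has the same form on the graph without $c$. The new $\nu$ is even and positive, and the new $\rho$ is the even function
\[
\tilde\rho(\sigma)=g_\sigma(y_1\sigma_v+y_2\sigma_w),
\qquad
g_\sigma(h)=\frac{\sum_{\sigma_c}\rho(\sigma_c,\sigma)\nu(\sigma_c,\sigma)e^{bh\sigma_c}}{\sum_{\sigma_c}\nu(\sigma_c,\sigma)e^{bh\sigma_c}} .
\]
Besides the spins that were involved before, these functions may involve $\sigma_v$ and $\sigma_w$. We call this operation \emph{removing} $c$.

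\begin{lemma}
\label{lem:corner}
If $\rho$ does not depend on $c$, then $\tilde\rho=\rho$. If $\rho$ depends on $c$, then $y_1$ and $y_2$ can be chosen so that $\tilde\rho$ depends on $w$.
\end{lemma}

\begin{proof}
The first statement is clear. For the second, suppose that $\tilde\rho$ does not depend on $w$ for any $y_1,y_2$, and fix $\sigma$. Choosing the signs so that $y_1\sigma_v=y_2\sigma_w=\pm1$, we get
\[
g_\sigma(2)=g_{\sigma^w}(0)=g_\sigma(-2).
\]
But $g_\sigma$ is strictly monotone unless $\rho(+,\sigma)=\rho(-,\sigma)$. Hence $\rho$ does not depend on $c$.
\end{proof}

\subsection{Expansion for two copies}
\label{ssec:expansion}

\begin{proof}[Proof of Theorem~\ref{thm:transmission}]
Suppose that $\rho$ is not constant and that $m(y,+)=m(y,-)$ for all $y$. We derive a contradiction in four steps.

\smallskip
\textbf{Step 1:} \textit{The pattern does not decouple its centre.}
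Let $Z_\xi(\sigma)$ be the sum, over the interior spins of $B$, of the product of the factors $1+ty_e\sigma_e$ over the inner edges, with $y_{e_0}=\xi$. It is a positive even function of the spins on the set $T'$ of vertices of $\partial B$ other than the corners.

Fix the spins on the left and right sides of $B$, and view $Z_\xi$ as a matrix indexed by the spins on the bottom and on the top. It is a product of row transfer matrices. Those for the vertical edges are tensor products of $2\times2$ matrices with determinant $\pm4t$, and those for the horizontal edges are positive diagonal matrices. All of them are invertible. Changing $\xi$ multiplies one of them by a diagonal matrix that is not a multiple of the identity. Therefore $Z_+/Z_-$ is not constant, and it depends on some $x'\in T'$. This is all that we shall use about the pattern.

\smallskip
\textbf{Step 2:} \textit{Moving the dependence of $\rho$ away from the corners.}
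The function $\rho$ depends on some vertex of $\partial R$. After a rotation or reflection of the whole picture, we may assume that this vertex is $(-a,k)$ with $k\le0$, where $-a$ is the first coordinate of the left side of $R$.

Remove the vertices of the left side one by one, from the bottom corner up to and including $(-a,0)$. At its turn, each of them has exactly two edges left, one going up and one going right. Before the last removal, we apply Lemma~\ref{lem:corner} with $w$ the upper neighbour. This ensures that $\rho$ always depends on some remaining vertex $(-a,k')$ with $k'\le0$. In particular, just before the last removal it depends on $(-a,0)$. We then apply the lemma with $w$ the right neighbour
\[
x=(-a+1,0).
\]

We keep the chosen signs on the removed edges, and again write $\nu$ and $\rho$ for the resulting functions. Now $\rho$ depends on $x$. Both functions involve only the set $T$, which consists of the remaining vertices of $\partial R$ and the right neighbours of the removed ones.

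\smallskip
\textbf{Step 3:} \textit{Expansion in the signs.}
Let $A$ be the graph that remains when we also delete the interior of $B$. All its edges are free. For spin configurations $\sigma,\sigma'$ on $A$, put
\[
\begin{aligned}
\Omega(\sigma,\sigma')&=\nu(\sigma)\nu(\sigma')\bigl(\rho(\sigma)-\rho(\sigma')\bigr),\\
K(\sigma,\sigma')&=Z_+(\sigma)Z_-(\sigma')-Z_-(\sigma)Z_+(\sigma').
\end{aligned}
\]
Clear the denominators in $m(y,+)=m(y,-)$ and symmetrize in the two copies. This shows that for all signs $y$ on $A$,
\[
\sum_{\sigma,\sigma'}\Omega(\sigma,\sigma')K(\sigma,\sigma')
\prod_{e}(1+ty_e\sigma_e)(1+ty_e\sigma'_e)=0 .
\]
Substitute $\sigma'_v=\sigma_vq_v$. The factor belonging to $e$ becomes
\[
(1+t^2q_e)+ty_e\sigma_e(1+q_e).
\]
The monomials $\prod_{e\in F}y_e$ are linearly independent functions of $y$. So for every set $F$ of edges of $A$,
\begin{equation}
\label{eq:coefficient}
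\sum_q\prod_{e\in F}(1+q_e)\prod_{e\notin F}(1+t^2q_e)
\sum_\sigma\Omega(\sigma,\sigma q)K(\sigma,\sigma q)\prod_{v\in\delta F}\sigma_v=0 .
\end{equation}
The weight of $q$ in this sum is positive if $q$ is constant on each component of $F$, and zero otherwise.

The function $\Omega(\sigma,\sigma^x)$ of the spins on $T$ is not identically zero. It is even, and it changes sign when the spin at $x$ is flipped. Hence there is a set $S\subset T$ of even size, containing $x$, for which the Fourier coefficient
\[
\sum_\sigma\Omega(\sigma,\sigma^x)\prod_{v\in S}\sigma_v
\]
is nonzero. By Step 1, $K(\sigma,\sigma^{x'})$ likewise has a nonzero Fourier coefficient at a set $S'\subset T'$ of even size that contains $x'$.

Suppose that we can find $F$ such that
\begin{enumerate}
\item[(i)] $\delta F=S\cup S'$;
\item[(ii)] $x$ and $x'$ lie in one component of $F$, and all other vertices of $T\cup T'$ lie in a second component.
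\end{enumerate}
If $q$ takes the same value on these two components, then $\Omega(\sigma,\sigma q)=0$, because $\rho$ is even. If it takes opposite values, then $\sigma q=\pm\sigma^x$ on $T$ and $\sigma q=\pm\sigma^{x'}$ on $T'$. Since $T$ and $T'$ are disjoint, the sum over $\sigma$ in \eqref{eq:coefficient} is then a fixed positive multiple of the product of our two Fourier coefficients. So the left-hand side of \eqref{eq:coefficient} is nonzero, which is the desired contradiction.

\smallskip
\textbf{Step 4:} \textit{Construction of $F$.}
Let $C$ be the following path. It runs straight from $x$ to $(-12,0)$, follows the boundary of $[-12,12]^2$, and finally runs straight to $x'$, perpendicularly to $\partial B$. We choose it within a closed half-plane, upper or lower, that contains $x'$.

Consider the plaquettes of $A$ that contain a vertex of $T\cup\partial B$ but contain neither $x$ nor $x'$. They do not meet $C$, and they cover $(T\cup T')\setminus\{x,x'\}$. They form two linked families: an outer collar, cut open at $x$, and an inner collar, cut open at $x'$. Join the two collars by a vertical column of plaquettes along the second coordinate axis, in the half-plane not used by $C$. Call the resulting linked family $\cH$, and let $P_0$ be a plaquette attached to the side of the column at distance $20$ from the first coordinate axis.

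The set $U=(S\setminus\{x\})\cup(S'\setminus\{x'\})$ has even size. Lemma~\ref{lem:tying} gives a set of edges with odd vertices $U$ that connects all vertices of $\cH$ and does not meet $C$. Its union with $C$ satisfies (i) and (ii).
\end{proof}

\section{Proofs of our results for the Ising model}
\label{sec:proofs}

In Section~\ref{ssec:inference} we reduce Theorems \ref{thm:pm}, \ref{thm:gauss} and~\ref{thm:toric} to a single proposition about hiding signs at random. We prove it for the $\pm J$ model in Section~\ref{ssec:pm} and for the Gaussian model in Section~\ref{ssec:gauss}. The corollaries are deduced in Section~\ref{ssec:thresholds}. Throughout, constants depend only on $I$ and $d$.

\subsection{Inference and erasures}
\label{ssec:inference}

We treat the box and the torus together. In both cases we introduce hidden signs $\tau=(\tau_e)_{e\in E}$, independent of $J$, and a sign $s=s(\tau)$ that is to be estimated.
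\begin{itemize}
\item In the box, $\tau_e=\sigma^*_e$, where $\sigma^*$ is uniform on $\Lambda_n$ and $+1$ outside, and $s=\sigma^*_o$. We let $E_0$ be the set of edges with both endpoints in $\Lambda_n$.
\item On the torus, $\tau$ is uniform among the edge signs with product $+1$ around every plaquette, and $s$ is the product of $\tau$ along a fixed horizontal or vertical circle. We let $E_0=E$ be the set of all edges.
\end{itemize}
\emph{Flipping} a vertex of $\Lambda_n$ or of the torus means changing the sign of $\tau$ on the edges at that vertex. This preserves the law of $\tau$. It also preserves $s$, except when the vertex is the origin of the box.

We observe $Y_e=J_e\tau_e$. Write $y_e$ for the sign of $Y_e$, and $\theta_e=\tanh(b|Y_e|)$, where $b$ is $b(p)$ or $b(\mu)$. In both models the magnitudes $|Y_e|$ are independent of $\tau$. Given $\tau$ and the magnitudes, the signs are independent, and $y_e$ has the law
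\begin{equation}
\label{eq:channel}
\tfrac12(1+\theta_ey_e\tau_e).
\end{equation}
So the conditional law of $\tau$ given $Y$ is proportional to $\exp(b\sum_eY_e\tau_e)$, which is the Ising measure with couplings $Y$ at inverse temperature $b$.

For any data $\cD$, define
\[
Q(\cD)=\E\bigl[\E(s\mid\cD)^2\bigr].
\]
If $\cD'$ determines $\cD$, then
\begin{equation}
\label{eq:refine}
Q(\cD')-Q(\cD)=\E\bigl[\bigl(\E(s\mid\cD')-\E(s\mid\cD)\bigr)^2\bigr]\ge0 .
\end{equation}
If $f$ is a function of $\cD$ with $|f|\le1$, then the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:CS}
\bigl(\E[sf]\bigr)^2\le Q(\cD).
\end{equation}

In the box, the substitution $\sigma\mapsto\sigma\sigma^*$ shows that $M_n$ equals $\E[sf]$, where $f$ is the magnetization at $o$ computed with the couplings $Y$. At $\beta=b$ we have $f=\E(s\mid Y)$, so that $M_n=Q(Y)$. Thus \eqref{eq:nishimori} is a case of \eqref{eq:CS}. The monotonicity stated after it follows from \eqref{eq:refine}, by revealing spins or adding noise.

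A \emph{ground state for $Y$} is a possible value of $\tau$ that maximizes $\sum_eY_e\tau_e$. Let $\hat s$ be the average of $s$ over the ground states for $Y$. Let $Y^\eta$ be the data obtained from $Y$ by hiding the sign of each edge of $E_0$ independently with probability $\eta$.

\begin{proposition}
\label{pro:main}
In the setting of each of Theorems \ref{thm:pm}, \ref{thm:gauss} and~\ref{thm:toric}, there is an $\eta>0$, depending only on $I$ and $d$, such that
\[
\bigl(\E[s\hat s]\bigr)^2\le Q(Y^\eta).
\]
\end{proposition}

Before proving this, we show how the theorems follow. We need a formula for the value of one sign. Suppose that $\cD$ includes $|Y_e|$, and that given $\cD$ and $\tau$ the sign $y_e$ still has the law \eqref{eq:channel}. Put
\[
a_e=\E(\tau_e\mid\cD),\qquad \kappa_e=\Cov(s,\tau_e\mid\cD).
\]
Given $\cD$, the sign $y_e$ has the law $\frac12(1+\theta_ey_ea_e)$. Revealing it changes the conditional mean of $s$ by $\theta_ey_e\kappa_e/(1+\theta_ey_ea_e)$. By \eqref{eq:refine},
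\begin{equation}
\label{eq:gain}
Q(\cD,y_e)-Q(\cD)=\E\Bigl[\frac{\kappa_e^2\,\theta_e^2}{1-a_e^2\theta_e^2}\Bigr].
\end{equation}

\begin{lemma}
\label{lem:erasure}
Let $Y'$ be defined like $Y$, but with the parameter of the couplings on $E_0$ changed to $p+\eps$, or to $\mu-\eps$. For every $\eta>0$ there is an $\eps>0$, depending only on $\eta$ and $I$, such that $Q(Y^\eta)\le Q(Y')$.
\end{lemma}

\begin{proof}
For $a\in[-1,1]$ let
\[
\varphi_p(a)=\E\Bigl[\frac{\theta_e^2}{1-a^2\theta_e^2}\Bigr].
\]
This function is positive and jointly continuous in $(p,a)$. So is its Gaussian analogue, since the integrand is at most $\sinh^2(b|J_e|)$. By compactness, we can choose $\eps$ such that $\varphi_{p+\eps}(a)\ge(1-\eta)\varphi_p(a)$ for all $a$ and all $p\in I$, and likewise for $\mu-\eps$.

Now pass from $Y^\eta$ to $Y'$ one edge at a time. Compute $a_e$ and $\kappa_e$ from the current data on the other edges. By \eqref{eq:gain}, the old observation of $e$ adds $(1-\eta)\E[\kappa_e^2\varphi_p(a_e)]$ to $Q$, and the new one adds $\E[\kappa_e^2\varphi_{p+\eps}(a_e)]$. So no step decreases $Q$.
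\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:pm} and~\ref{thm:gauss}]
At $\beta=\infty$ we have $M_n=\E[s\hat s]$. By Proposition~\ref{pro:main} and Lemma~\ref{lem:erasure}, its square is at most $Q(Y')$. Revealing all spins $\sigma^*_v$ outside $\Lambda_{n-1}$ can only increase $Q$. After this, only the edges touching $\Lambda_{n-1}$ matter. They all lie in $E_0$ and so carry the new parameter. The resulting value of $Q$ is therefore $M_{n-1}$ on the Nishimori line at the new parameter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
Given $J$, the configuration $Y$ is uniform among the edge signs with the same plaquette products as $J$. So a decoder can generate $Y$ from its input. Its candidates are $\hat J=Y\hat\tau$, where $\hat\tau$ is a possible value of $\tau$. It succeeds exactly when $\hat\tau$ and $\tau$ have the same products along the horizontal circle and along the vertical circle. The matching decoder takes for $\hat\tau$ a uniform ground state for $Y$.

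Write $F=F^{\MW}_L(p)$, and assume that $F\le\frac12$, as otherwise there is nothing to prove. For either choice of $s$ we have $\E[s\hat s]\ge1-2F$. Proposition~\ref{pro:main} and Lemma~\ref{lem:erasure} give
\[
Q(Y')\ge(1-2F)^2\ge1-4F .
\]
At the parameter $p+\eps$, estimate $s$ by the sign of $\E(s\mid Y')$. The error probability is
\[
\tfrac12\bigl(1-\E|\E(s\mid Y')|\bigr)\le\tfrac12\bigl(1-Q(Y')\bigr)\le2F .
\]
Doing this for both circles gives a decoder that fails with probability at most $4F$.
\end{proof}

\subsection{The \texorpdfstring{$\pm J$}{+-J} model}
\label{ssec:pm}

\begin{proof}[Proof of Proposition~\ref{pro:main} for the $\pm J$ model]
Cut the box or the torus, by horizontal and vertical lattice lines, into rectangles with side lengths between $60$ and $119$. We call them \emph{blocks}; neighbouring blocks share a side. In the box we include the coordinate axes among the lines, so that $o$ is not interior to a block. On the torus we use at least three lines in each direction. Every edge of $E_0$ lies in a block. Let $N$ be an upper bound for the number of edges of a block.

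In each block, place a translate of $B$ whose middle vertex is at distance at least $30$ from the sides. Equip it with the pattern of Theorem~\ref{thm:screening}.

\smallskip
\textit{Two ways of hiding signs.}
Let $\eta\in[0,\frac12]$ and $r\in[0,1]$. Attach a coin to each edge of $E_0$, which is \emph{on} with probability $\eta$, and a coin to each block, which is on with probability $r$. All coins are independent of each other and of everything else.

First hide the sign of every edge whose coin is on. Then hide the sign of the centre of a block if the coin of the block is on, and the other inner edges of the block are all visible and show the pattern. Let $Q(\eta,r)$ be the value of $Q$ for the data consisting of the coins and the visible signs.

Whether a sign is hidden is determined by the coins and by other signs that are visible. So the conditional law of $\tau$ given the data is proportional to the product of $1+ty_e\tau_e$ over the visible edges, where $t=\tanh b$.

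If a block shows the pattern, then by Theorem~\ref{thm:screening} every ground state has $\tau_e=+1$ on its centre $e$, whatever the sign $y_e$. The set of ground states is therefore the same for both values of $y_e$. Changing the hidden signs one at a time, we see that $\hat s$ is a function of the data when $\eta=0$. By \eqref{eq:CS},
\begin{equation}
\label{eq:ends}
\bigl(\E[s\hat s]\bigr)^2\le Q(0,1),\qquad\text{while}\qquad Q(\eta,0)=Q(Y^\eta).
\end{equation}
The function $Q(\eta,r)$ is a polynomial. Each of its two partial derivatives is the sum, over the corresponding coins, of the change in $Q$ when that coin is switched from off to on. We now estimate these changes.

\smallskip
\textit{The effect of the outside on a block.}
For a block $R$, let $\cO_R$ consist of the coins and visible signs of the edges not in $R$, and the coins of the other blocks. These data do not involve the signs or coins of $R$.

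On $R$ we can write $\tau_e=\sigma_e$ for a spin configuration $\sigma$ that is unique up to a global sign, which we choose at random. Flipping an interior vertex of $R$ affects neither $s$ nor the law of $\cO_R$. Hence, given $\cO_R$, the law of $\sigma$ is proportional to an even function $\nu_R$ of the spins on $\partial R$. For the same reason,
\[
\rho_R=\E(s\mid\sigma,\cO_R)
\]
is an even function of the spins on $\partial R$. Flipping a vertex of $\partial R$ changes $\tau$ on at most two edges outside $R$. It therefore changes $\nu_R$ by a factor between $e^{-4b}$ and $e^{4b}$.

Write $\osc_R=\max\rho_R-\min\rho_R$, which is a function of $\cO_R$. Given $\cO_R$ and any further data from $R$, the conditional mean of $s$ is an average of $\rho_R$. So by \eqref{eq:refine}, for either state of the coin of an edge of $R$, the value of $Q$ lies between $Q(\cO_R)$ and $Q(\cO_R)+\E[\osc_R^2]$. It follows that
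\begin{equation}
\label{eq:deta}
\frac{\partial Q}{\partial\eta}\ge-N\sum_R\E[\osc_R^2].
\end{equation}

\smallskip
\textit{The value of a centre.}
Suppose that all signs in $R$ are visible and that $R$ shows the pattern. Then the conditional mean of $s$ is the quantity $m(y,\xi)$ of \eqref{eq:m}, with $\nu=\nu_R$ and $\rho=\rho_R$. We claim that there is a constant $c>0$ such that
\begin{equation}
\label{eq:uniform}
\max_y\,|m(y,+)-m(y,-)|\ge c\,\osc_R .
\end{equation}
To see this, normalize $\nu_R$ to have sum $1$. If $\osc_R>0$, apply an affine map to $\rho_R$ so that its minimum is $0$ and its maximum is $1$. For each of the finitely many shapes of $R$, the triple $(t,\nu_R,\rho_R)$ then ranges over a compact set on which $0<t<1$ and $\nu_R>0$. The left-hand side of \eqref{eq:uniform} is continuous on this set, and it is positive by Theorem~\ref{thm:transmission}. This proves the claim.

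Let $y^*$ attain the maximum in \eqref{eq:uniform}; we can take it to be a function of $\cO_R$. For $\xi=\pm$, consider the event that all edge coins in $R$ are off, and that the signs in $R$ are given by $y^*$, the pattern and $\xi$. Given $\cO_R$, each of these two events has probability at least $(p/2)^N$. If the coin of $R$ is off, the conditional mean of $s$ on them is $m(y^*,\xi)$. If it is on, the conditional mean is the same on both events.

The data with this coin off determine the data with it on. By \eqref{eq:refine} and \eqref{eq:uniform}, switching it on therefore lowers $Q$ by at least $\frac12(p/2)^Nc^2\,\E[\osc_R^2]$. Thus there is a constant $c'>0$ such that
\begin{equation}
\label{eq:dr}
-\frac{\partial Q}{\partial r}\ge c'\sum_R\E[\osc_R^2].
\end{equation}

Put $\eta_0=\min(\frac12,c'/N)$. By \eqref{eq:deta} and \eqref{eq:dr}, the function $\lambda\mapsto Q(\lambda\eta_0,1-\lambda)$ is nondecreasing on $[0,1]$. Hence $Q(0,1)\le Q(\eta_0,0)$, and \eqref{eq:ends} completes the proof.
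\end{proof}

\subsection{The Gaussian model}
\label{ssec:gauss}

For continuous couplings, screening takes place on an open set. Theorem~\ref{thm:transmission} can then be replaced by the fact that a nonzero polynomial does not vanish on an open set.

\begin{proof}[Proof of Proposition~\ref{pro:main} for the Gaussian model]
Call an edge \emph{weak} if $|Y_e|\le1$, \emph{strong} if $|Y_e|>8d$, and \emph{medium} otherwise. We refer to this as its \emph{type}. For each $e\in E_0$, fix a plaquette in $\Lambda_n$ that contains $e$, and let $N(e)$ be the set of edges touching this plaquette. Call $e$ \emph{screened} if the other three edges of the plaquette are strong and all remaining edges of $N(e)$, including $e$, are weak. This depends only on the magnitudes.

If $e$ is screened, every ground state satisfies the three strong edges. Indeed, they form a path. If one of them is unsatisfied, flip the vertices of the path on one side of it. This satisfies that edge and otherwise affects fewer than $8d$ edges, all weak, so it increases $\sum_fY_f\tau_f$. The value of $\tau_e$ in a ground state is thus determined by the signs of the strong edges. Strong edges are never screened, so $\hat s$ does not depend on the signs of the screened edges.

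Let $\eta,r\in[0,\frac12]$. Give each edge of $E_0$ two independent coins, which are on with probabilities $\eta$ and $r$. Hide its sign if the first coin is on, or if the second is on and the edge is screened. Let $Q(\eta,r)$ be the value of $Q$ for the data consisting of the magnitudes, the coins and the visible signs. As before,
\begin{equation}
\label{eq:endsG}
\bigl(\E[s\hat s]\bigr)^2\le Q(0,\tfrac12)\qquad\text{and}\qquad Q(\eta,0)=Q(Y^\eta).
\end{equation}
Let $g_e=\kappa_e^2\theta_e^2/(1-a_e^2\theta_e^2)$, computed from all the data except the sign and the coins of $e$. By \eqref{eq:gain},
\begin{equation}
\label{eq:derG}
-\frac{\partial Q}{\partial\eta}\le\sum_{e\in E_0}\E[g_e],
\qquad
-\frac{\partial Q}{\partial r}\ge\frac12\sum_{e\in E_0}\E[g_e;\,e\text{ screened}].
\end{equation}
We will show that there is a constant $C\ge1$ such that for every $e\in E_0$,
\begin{equation}
\label{eq:compareG}
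\E[g_e]\le C\,\E[g_e;\,e\text{ screened}].
\end{equation}

Let $N'$ consist of $N(e)$ and all $f\in E_0$ for which $N(f)$ meets $N(e)$. Its size is bounded in terms of $d$. Let $\cG$ consist of the types of all edges outside $N(e)$, together with the magnitudes, coins and visible signs of all edges outside $N'$. Note that these types and coins determine which signs outside $N'$ are visible. Given $\cG$, the magnitudes and coins in $N'$ are independent of each other and of $\tau$. The magnitudes in $N'\setminus N(e)$ are conditioned on their types, and the other variables keep their original laws.

For $\vartheta\in[-1,1]^{N'\setminus\{e\}}$, put $W=\prod_f(1+\vartheta_f\tau_f)$ and
\[
\begin{aligned}
Z(\vartheta)&=\E(W\mid\cG),\\
\Delta(\vartheta)&=\E(s\tau_eW\mid\cG)\,\E(W\mid\cG)-\E(sW\mid\cG)\,\E(\tau_eW\mid\cG).
\end{aligned}
\]
Then $\Delta$ is a polynomial of degree at most $2$ in each variable. Write $\|\Delta\|$ for the maximum of $|\Delta|$ on the cube.

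Fix the magnitudes and coins in $N'$, and suppose that $k$ signs in $N'\setminus\{e\}$ are visible. Set $\vartheta_f=\theta_fy_f$ for the visible edges and $\vartheta_f=0$ for the hidden ones. By \eqref{eq:channel}, a given choice of the visible signs has conditional probability $2^{-k}Z(\vartheta)$, and for this choice $\kappa_e=\Delta(\vartheta)/Z(\vartheta)^2$. The conditional mean of $g_e$ is therefore
\begin{equation}
\label{eq:conditional}
2^{-k}\sum_{\text{visible signs}}\frac{\Delta(\vartheta)^2}{Z(\vartheta)^3}\,\frac{\theta_e^2}{1-a_e^2\theta_e^2}.
\end{equation}

For an upper bound we use $Z(\vartheta)\ge\prod_{f\in N'\setminus\{e\}}(1-\theta_f)$. It shows that \eqref{eq:conditional} is at most $\|\Delta\|^2\prod_{f\in N'}(1-\theta_f)^{-3}$. Since $(1-\theta_f)^{-1}\le e^{2b|Y_f|}$, each factor has a bounded mean given the type of $f$. Hence
\[
\E(g_e\mid\cG)\le C_1\|\Delta\|^2 .
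\]

For a lower bound, restrict to the event that all coins in $N'$ are off, that $e$ is screened, and that each magnitude in $N'$ lies in $[\frac12,1]$, $[2,3]$ or $[8d+1,8d+2]$, according to its type. Keep only the term of \eqref{eq:conditional} in which all signs are positive, and use $Z(\vartheta)\le2^{|N'|}$. On this event $\theta_e$ is bounded below, and $\vartheta$ ranges over a box $\Theta$ with a density that is bounded below. The side lengths of $\Theta$ are bounded below as well. Consequently,
\[
\E(g_e;\,e\text{ screened}\mid\cG)\ge c_1\int_\Theta\Delta(\vartheta)^2\,d\vartheta\ge c_2\|\Delta\|^2 .
\]
The last step is the equivalence of norms on a finite-dimensional space of polynomials. It is uniform because $\Theta$ belongs to a compact family of nondegenerate boxes. This proves \eqref{eq:compareG}.

Put $\eta_0=1/(4C)$. By \eqref{eq:derG} and \eqref{eq:compareG}, the function $\lambda\mapsto Q(\lambda\eta_0,\frac12(1-\lambda))$ is nondecreasing on $[0,1]$. Hence $Q(0,\frac12)\le Q(\eta_0,0)$, and \eqref{eq:endsG} completes the proof.
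\end{proof}

\subsection{The thresholds}
\label{ssec:thresholds}

We first recall why the thresholds are nontrivial. Peierls arguments show that $p_N>0$ on $\Z^2$ \cite{HM} and that $p_{\MW}>0$ \cite{DKLP}. In any dimension $d\ge2$, we may discard all observations except the signs in one coordinate plane. This gives $p_N>0$ and $\mu_N<\infty$.

In the other direction, a sign with the law \eqref{eq:channel} can be generated by showing $\tau_e$ with probability $\theta_e$ and a fair coin otherwise. If $\E[\theta_e]$ is small, the edges on which $\tau_e$ is shown form a subcritical percolation. With probability tending to $1$, they neither join $o$ to the outside of the box nor wind around the torus, and then they carry no information about $s$. Hence $p_N<\frac12$, $\mu_N>0$ and $p_{\MW}\le p_{\opt}<\frac12$.

\begin{proof}[Proof of Corollary~\ref{cor:reentrance}]
Apply Theorem~\ref{thm:pm} to an interval $I$ that has $p_N$ in its interior. The inequality remains true if $\eps$ is decreased, so we may assume that $[p_N-\eps,p_N]\subset I$. For $p\in(p_N-\eps,p_N)$, the magnetization on the Nishimori line has a positive limit at $p$ and tends to $0$ at $p+\eps$. The theorem then shows that $M_n(p,\infty)\to0$. The Gaussian case follows in the same way from Theorem~\ref{thm:gauss}.
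\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
Apply Theorem~\ref{thm:toric} to an interval $I$ that has $p_{\MW}$ in its interior. There are values of $p$ arbitrarily close to $p_{\MW}$ for which $F^{\MW}_L(p)\to0$. For each of them $F^{\opt}_L(p+\eps)\to0$, so that $p_{\opt}\ge p_{\MW}+\eps$.
\end{proof}

\begin{remark}
The only property of $\hat s$ that we used is that it does not depend on the screened signs. Theorem~\ref{thm:toric} therefore also holds for any other way of breaking ties that depends only on the set of ground states for $Y$, such as choosing the homology class that contains most of them.
\end{remark}

\end{document}
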